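\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\act}{\curvearrowright}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Sub}{\operatorname{Sub}}

\title[Isotropy and the intersection property]{Isotropy Subgroups and the Ideal Intersection Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
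We characterize the ideal intersection property of the essential $C^*$-algebra of an arbitrary \'etale groupoid in terms of $C^*$-simple isotropy. If the groupoid is covered by countably many open bisections, the property holds exactly when a comeager set of units have $C^*$-simple isotropy groups. No minimality, Hausdorffness, compactness or metrizability is assumed, so the result applies to every action of a countable group on a locally compact space. Two examples show that ``comeager'' is the correct quantifier. A minimal Hausdorff groupoid with a $C^*$-simple isotropy group can have a non-simple reduced $C^*$-algebra, which answers a question of Boldrini. An action with simple reduced crossed product can have an open stabilizer with non-trivial center, which refutes the pointwise form of a question of Ozawa. The latter cannot happen for linear groups in characteristic zero.
\end{abstract}

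\maketitle

When a discrete group $G$ acts on a locally compact Hausdorff space $X$, the ideals of the reduced crossed product $G\ltimes_rC_0(X)$ are usually studied through their intersections with $C_0(X)$. The crossed product has the \emph{intersection property} if every non-zero closed ideal meets $C_0(X)$ non-trivially. Simplicity is equivalent to this property together with minimality of the action.

The same definition and the same equivalence apply to an \'etale groupoid $\cG$ with unit space $X$. If $\cG$ is not Hausdorff, the appropriate algebra is the essential $C^*$-algebra $C^*_\ess(\cG)$ of Kwa\'sniewski and Meyer~\cite{KM}. It equals $C^*_r(\cG)$ in the Hausdorff case.

For actions of amenable groups, the intersection property is equivalent to topological freeness~\cite{KT,ArSp}. Beyond that case it is compatible with large stabilizers, as Powers' theorem on $C^*_r(\bF_2)$ already shows~\cite{Pow}. Ozawa~\cite{Oz} proved that one $C^*$-simple stabilizer makes the crossed product of a minimal action on a compact space simple, and asked about the converse. Kawabe~\cite{Kaw} showed that, without minimality, a dense set of points with $C^*$-simple stabilizers gives the intersection property.

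In the converse direction, Hartman and Kalantar~\cite{HK} proved that if $G$ is countable, $X$ is compact and $G\ltimes_rC(X)$ is simple, then some stabilizer has trivial amenable radical. Bray and Kennedy~\cite{BK}, and independently Boldrini, then showed that a comeager set of points have $C^*$-simple stabilizers, and Boldrini~\cite{Bol} extended this characterization of simplicity to minimal, second countable, Hausdorff groupoids with compact unit space. These results leave the following question.
\begin{center}
\textit{Does $C^*$-simplicity of isotropy govern the intersection property\\ for every \'etale groupoid?}
\end{center}

The proofs in~\cite{BK,Bol} use minimality and compactness to produce a confined family of amenable subgroups, and then apply the criteria of Kawabe~\cite{Kaw} and of Kennedy, Kim, Li, Raum and Ursu~\cite{KKLRU}. For groupoids, the latter criterion is itself proved only under additional hypotheses, such as topological transitivity.

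We construct the relevant ideal directly. As in~\cite{HK}, the point is to attach amenable subgroups to the isotropy groups in a canonical way. As in~\cite{BK,Bol}, we take them from the Furstenberg boundaries of the isotropy groups and use Baire category. The new step is to encode these subgroups in a $C^*$-seminorm that is generically lower semicontinuous in the unit. This makes the argument local, and it allows us to pass to limits over subgroupoids.

Unit spaces are always locally compact and Hausdorff. A property holds for \emph{generic} $x$ if it holds on a comeager set. We call an \'etale groupoid \emph{countably covered} if it is a union of countably many open bisections. Examples are $\sigma$-compact groupoids and all transformation groupoids of countable groups. The trivial group counts as $C^*$-simple.

\begin{theo}\label{main}
Let $\cG$ be an \'etale groupoid, not necessarily Hausdorff, with unit space $X$.
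\begin{enumerate}
\item[(a)] If $\cG$ is countably covered, then $C^*_\ess(\cG)$ has the intersection property if and only if the isotropy group $\cG^x_x$ is $C^*$-simple for generic $x\in X$.
\item[(b)] In general, $C^*_\ess(\cG)$ has the intersection property if and only if every countable family of open bisections lies in a countably covered open subgroupoid $\cH\supseteq X$ such that $\cH^x_x$ is $C^*$-simple for generic $x\in X$.
\end{enumerate}
\end{theo}

Adding minimality to these conditions characterizes the simplicity of $C^*_\ess(\cG)$ for all \'etale groupoids. The passage to subgroupoids in (b) is necessary; see \cite[Example 3.6]{BK} and Remark~\ref{rem:unc}. For group actions we obtain the converse of Kawabe's sufficient condition.

\begin{coro}\label{cor:act}
Let a countable group $G$ act on a locally compact Hausdorff space $X$. The following are equivalent:
\begin{enumerate}
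\item $G\ltimes_rC_0(X)$ has the intersection property;
\item $G_x$ is $C^*$-simple for a dense set of $x\in X$;
\item $G_x$ is $C^*$-simple for generic $x\in X$.
\end{enumerate}
\end{coro}

The quantifier in Theorem~\ref{main}(a) cannot be changed in either direction, even in the minimal case. Boldrini~\cite{Bol} left open whether one $C^*$-simple isotropy group forces a minimal Hausdorff groupoid to have a simple reduced $C^*$-algebra. Theorem~\ref{thm:dense} shows that it does not. Next, let $G^o_x$ denote the \emph{open stabilizer} of $x$, the group of elements acting trivially near $x$. The form of Ozawa's question recorded by Gardella \cite[after Problem 6.2.1]{Gar} asks whether simplicity of the crossed product forces \emph{every} $G_x^o$ to be $C^*$-simple. Theorem~\ref{thm:urs} gives a counterexample. For linear groups, on the other hand, Theorem~\ref{main}(b) gives a positive answer, with no countability assumption.

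\begin{coro}\label{cor:lin}
Let $G$ be a linear group over a field of characteristic zero, regarded as a discrete group and acting on a locally compact Hausdorff space $X$. If $G\ltimes_rC_0(X)$ is simple, then $G^o_x$ is $C^*$-simple for every $x\in X$.
\end{coro}

\begin{rem}
The kernel $J$ of $C^*_r(\cG)\to C^*_\ess(\cG)$ meets $C_0(X)$ trivially. So for non-Hausdorff $\cG$, the reduced algebra has the intersection property if and only if $J=0$ and the condition of Theorem~\ref{main} holds.
\end{rem}

We now set up notation and prove three lemmas.

For a discrete group $H$, let $\Sub(H)\subseteq\{0,1\}^H$ be the compact space of its subgroups, and let $\|\cdot\|_r$ be the reduced norm on $\bC H$. For $A\le H$, let $\lambda_{H/A}$ be the quasi-regular representation, and extend the indicator function $1_A$ linearly to $\bC H$. Since $\delta_A$ is a cyclic vector, for $a\in\bC H$ and $c\ge0$ we have
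\begin{equation}\label{eq:cyc}
\|\lambda_{H/A}(a)\|\le c\iff 1_A(b^*a^*ab)\le c^2\,1_A(b^*b)\ \text{ for all }b\in\bC H .
\end{equation}
Define
\[
\|a\|_\partial=\inf\big\{\|\lambda_{H/A}(a)\| : A\le H\text{ amenable}\big\}\le\|a\|_r .
\]

We use the following facts about the Furstenberg boundary $\partial_FH$, all contained in~\cite{KK,BKKO}. Every Dirac mass on $\partial_FH$ is a limit of translates of any given probability measure. The stabilizers $H_z$, $z\in\partial_FH$, are amenable, and the fixed set of each element is clopen. Finally, $H$ is $C^*$-simple if and only if $H\act\partial_FH$ is topologically free.

Part (i) below is a norm version of the maximality theorem of Le Boudec and Matte Bon \cite[Theorem 2.16]{LBMB}, and part (ii) goes back to \cite[Section 3]{BKKO}.

\begin{lem}\label{lem:group}
Let $H$ be a discrete group.
\begin{enumerate}
\item[(i)] $\|a\|_\partial=\|\lambda_{H/H_z}(a)\|$ for all $z\in\partial_FH$ and $a\in \bC H$.
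\item[(ii)] $H$ is $C^*$-simple if and only if $\|\cdot\|_\partial=\|\cdot\|_r$ on $\bC H$.
\item[(iii)] If $K\le H$ and $a\in\bC K$, then $\|a\|_\partial$ computed in $K$ is at most $\|a\|_\partial$ computed in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) An amenable $A\le H$ fixes a probability measure $m$ on $\partial_FH$. Choose a net with $h_im\to\delta_z$ and $h_iAh_i^{-1}\to A'$. Then $A'\le H_z$, and $\|\lambda_{H/A'}(a)\|\le\|\lambda_{H/A}(a)\|$ by~\eqref{eq:cyc}. As $H_z$ is amenable, $\lambda_{H_z/A'}$ weakly contains the trivial representation. Inducing to $H$ gives $\|\lambda_{H/H_z}(a)\|\le\|\lambda_{H/A'}(a)\|$. So the infimum is attained at $H_z$.

(ii) By (i), $\|\cdot\|_\partial$ is a non-zero $C^*$-seminorm dominated by $\|\cdot\|_r$, so the two agree if $H$ is $C^*$-simple. Conversely, suppose they agree, and let $\pi=\lambda_{H/H_z}$ act on $\ell^2(Hz)$. The canonical trace then extends to a state $\phi$ on $B(\ell^2(Hz))$, with $\phi(\pi(h))=0$ for $h\ne e$. Let $C(\partial_FH)$ act by multiplication. Replacing $\phi$ by a limit of its conjugates, we may assume that it restricts to $\delta_z$ on $C(\partial_FH)$. For $h\in H_z$, the indicator function $q$ of the fixed set of $h$ satisfies $\phi(q)=1$ and $\pi(h)q=q$. Hence $\phi(\pi(h))=1$, and $h=e$. Thus $H$ acts freely on a dense orbit of $\partial_FH$, and is $C^*$-simple.

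(iii) The restriction of $\lambda_{H/A}$ to $K$ contains $\lambda_{K/(A\cap K)}$.
\end{proof}

Let $\cG$ be an \'etale groupoid with unit space $X$, source map $s$ and range map $r$. Put $\cG_x=s^{-1}(x)$ and $\cG_x^y=\cG_x\cap r^{-1}(y)$. The convolution algebra $C_c(\cG)$ is the span of the spaces $C_c(B)$, extended by zero, where $B$ runs over the open bisections. By a partition of unity, any family of open bisections covering $\cG$ suffices. The reduced norm is the supremum of the norms in the representations
\[
\lambda_x(f)\delta_\gamma=\sum_{\alpha\in\cG_{r(\gamma)}}f(\alpha)\delta_{\alpha\gamma}\qquad\text{on }\ell^2(\cG_x).
\]
The vector $\delta_x$ is cyclic for $\lambda_x$, and its vector state $E_x$ satisfies $E_x(f)=f(x)$. The set
\[
J=\{b\in C^*_r(\cG): E_x(b^*b)=0\text{ for generic }x\}
\]
is a closed two-sided ideal, and $C^*_\ess(\cG)=C^*_r(\cG)/J$; see~\cite{KM,KKLRU}. If $\cH\supseteq X$ is an open subgroupoid, then $C^*_r(\cH)\subseteq C^*_r(\cG)$ compatibly with the states $E_x$. So the essential seminorms of $\cH$ and $\cG$ agree on $C_c(\cH)$.

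Call a $C^*$-seminorm $p$ on $C_c(\cG)$ \emph{admissible} if $p\le\|\cdot\|_\ess$ and $p$ is the supremum norm on $C_c(X)$. The intersection property says precisely that $\|\cdot\|_\ess$ is the only admissible seminorm.

A \emph{local section} is a continuous map $\beta$ from an open subset of $X$ to $\cG$ such that $\beta(y)\in\cG^y_y$. Its image is an open bisection, so two local sections that agree at a point agree near that point. A \emph{local element} is a finite formal sum $a=\sum_jc_j\beta_j$ of local sections, with $c_j\in\bC$. It has a value $a(y)\in\bC\cG^y_y$ at each point of the common domain $U_a$ of the $\beta_j$. For $u\in C_c(U_a)$, let $ua\in C_c(\cG)$ be the function that restricts to $u(y)a(y)$ on $\cG^y_y$ for $y\in U_a$, and vanishes elsewhere.

Suppose that $\cG=\bigcup_{n\in\bN}B_n$ with $B_n$ open bisections. Let $\beta_n$ be the local section whose image is the intersection of $B_n$ with the interior of the isotropy. We write $\cD=\cD(\cG)$ for the countable set of local elements formed from the $\beta_n$ with coefficients in $\bQ(i)$.

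In a groupoid, a limit of amenable isotropy subgroups need not be amenable (see~\cite{Bol}). The proof of the next lemma shows that this defect is confined to a meager set. The assertion about the reduced norm is closely related to a theorem of Christensen and Neshveyev \cite[Theorem 5.1]{CN}.

\begin{lem}\label{lem:generic}
If $\cG$ is countably covered, there is an invariant comeager set $X_0=X_0(\cG)\subseteq X$ with the following properties.
\begin{enumerate}
\item[(i)] For $x\in X_0$, every element of $\cG^x_x$ equals $\beta_n(x)$ for some $n$.
\item[(ii)] $\|f\|_\ess=\sup_{x\in Y}\|\lambda_x(f)\|$ for every $f\in C_c(\cG)$ and every comeager $Y\subseteq X_0$.
\item[(iii)] For every local element $a$, the function $y\mapsto\|a(y)\|_r$ is continuous on $U_a\cap X_0$, and $y\mapsto\|a(y)\|_\partial$ is lower semicontinuous on $U_a\cap X_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $B_n\cap X$ is open, and $F_n=\{y: B_n\cap\cG^y_y\neq\emptyset\}$ is relatively closed in the open set $s(B_n)$. Both therefore have nowhere dense boundary in $X$. Let $X_1$ be the complement of all these boundaries. Let $x\in X_1$ and $h\in B_n\cap\cG^x_x$. Then $x$ is interior to $F_n$, so $h=\beta_n(x)$, which gives (i) on $X_1$. If moreover $h\ne x$, then $x$ is not in $B_n\cap X$, hence not in its closure. Thus
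\begin{equation}\label{eq:haus}
\beta_n(y)\ne y\quad\text{for all $y$ near $x$.}
\end{equation}

For $f\in C_c(B_n)$, the function $f|_X$ is continuous off the boundary of $B_n\cap X$. By uniform approximation, $y\mapsto E_y(b)$ is continuous at each point of $X_1$ for every $b\in C^*_r(\cG)$. So for $x\in X_1$ the state $E_x$ vanishes on $J$, and hence so does $\lambda_x$. Conversely, if $\lambda_x(b)=0$ for generic $x$, then $b\in J$. This proves (ii) for comeager $Y\subseteq X_1$.

For (iii), let $y_i\to x$ be a convergent net in $U_a\cap X_1$. Put $H=\cG^x_x$ and $H_i=\cG^{y_i}_{y_i}$, and let $A_i\le H_i$ be any subgroups. Choose a local section through each $h\in H$, and let $\theta_i(h)\in H_i$ be its value at $y_i$, which is defined for large $i$. Extend $\theta_i$ linearly. For fixed $h,k\in H$ we eventually have $\theta_i(hk)=\theta_i(h)\theta_i(k)$, and also $\theta_i(a(x))=a(y_i)$. Along a subnet, $1_{A_i}\circ\theta_i$ converges pointwise, and the limit is $1_A$ for a subgroup $A\le H$. Applying~\eqref{eq:cyc} to the elements $\theta_i(b)$ and passing to the limit, we obtain
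\begin{equation}\label{eq:lsc}
\|\lambda_{H_i/A_i}(a(y_i))\|\le c\ \text{ for all }i\quad\Longrightarrow\quad\|\lambda_{H/A}(a(x))\|\le c .
\end{equation}

If all the $A_i$ are trivial, then so is $A$, by~\eqref{eq:haus}. Hence $y\mapsto\|a(y)\|_r$ is lower semicontinuous on $U_a\cap X_1$, and its points of discontinuity form a meager set. Let $M$ be the union of these sets over $a\in\cD$, together with $X\setminus X_1$. Put $X_0=X\setminus r(s^{-1}(M))$. This set is invariant, and it is comeager because each $B_n$ acts by a homeomorphism between open sets. Near a point of $X_0$, any local element is a uniform limit of members of $\cD$. So $y\mapsto\|a(y)\|_r$ is continuous on $U_a\cap X_0$ for every local element $a$.

Finally, suppose that $y_i\to x$ in $U_a\cap X_0$ and $\|a(y_i)\|_\partial\le c$. By Lemma~\ref{lem:group}(i), we can choose amenable $A_i$ satisfying the hypothesis of~\eqref{eq:lsc}. For a finite set $S\subseteq A$ we eventually have $\theta_i(S)\subseteq A_i$. The continuity just proved gives
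\[
\Big\|\sum_{h\in S}h\Big\|_r=\lim_i\Big\|\sum_{h\in S}\theta_i(h)\Big\|_r=|S| .
\]
By Kesten's criterion, $A$ is amenable. Now~\eqref{eq:lsc} yields $\|a(x)\|_\partial\le c$.
\end{proof}

\begin{lem}\label{lem:norm}
If $\cG$ is countably covered, there is an admissible seminorm $p_\cG$ such that, for every local element $a$ and every $u\in C_c(U_a)$,
\[
p_\cG(ua)=\sup_{y\in U_a\cap X_0}|u(y)|\,\|a(y)\|_\partial,
\qquad
\|ua\|_\ess=\sup_{y\in U_a\cap X_0}|u(y)|\,\|a(y)\|_r .
\]
\end{lem}

\begin{proof}
Let $x\in X_0$ and $H=\cG^x_x$, and let $A$ be the stabilizer of a point of $\partial_FH$. Represent $C_c(\cG)$ on $\ell^2(\cG_x/A)$ by
\[
\pi_x(f)\delta_{\gamma A}=\sum_{\alpha\in\cG_{r(\gamma)}}f(\alpha)\delta_{\alpha\gamma A}.
\]
The vector $\delta_A$ is cyclic, with vector state $f\mapsto\sum_{h\in A}f(h)$. Since $A$ is amenable, this state is a limit of vector states of $\lambda_x$, given by almost invariant unit vectors in $\ell^2(A)\subseteq\ell^2(\cG_x)$. Hence $\|\pi_x(f)\|\le\|\lambda_x(f)\|$. By Lemma~\ref{lem:generic}(ii), $p_\cG(f)=\sup_{x\in X_0}\|\pi_x(f)\|$ is a $C^*$-seminorm dominated by $\|\cdot\|_\ess$.

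The operator $\pi_x(ua)$ preserves each summand of $\ell^2(\cG_x/A)=\bigoplus_y\ell^2(\cG^y_x/A)$, where $y$ runs over the orbit of $x$. It vanishes on the summands with $y\notin U_a$. For $y\in U_a$, a choice of $\gamma\in\cG^y_x$ identifies its restriction with $u(y)\lambda_{H/A}(\gamma^{-1}a(y)\gamma)$. By Lemma~\ref{lem:group}(i), this operator has norm $|u(y)|\,\|a(y)\|_\partial$. Since $X_0$ is invariant, the first formula follows. The same computation with $A$ trivial gives the second. Taking for $a$ the unit section shows that $p_\cG$ is admissible.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{main}}(a).~
Assume the intersection property, so that $p_\cG=\|\cdot\|_\ess$. For a local element $a$ and $c\ge0$, put
\[
N_{a,c}(\cG)=\{y\in U_a:\ \|a(y)\|_\partial\le c<\|a(y)\|_r\}.
\]
We claim that $N=N_{a,c}(\cG)\cap X_0$ is nowhere dense. Otherwise $N\cap V$ is dense in some non-empty open $V\subseteq U_a$, and lower semicontinuity gives $\|a(y)\|_\partial\le c$ on all of $V\cap X_0$. Pick $x\in N\cap V$ and $u\in C_c(V)$ with $0\le u\le1=u(x)$. By Lemma~\ref{lem:norm},
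\[
p_\cG(ua)\le c<\|a(x)\|_r\le\|ua\|_\ess ,
\]
a contradiction. By Lemmas~\ref{lem:group}(ii) and~\ref{lem:generic}(i), every $x\in X_0$ whose isotropy group is not $C^*$-simple lies in $N_{a,c}(\cG)$ for some $a\in\cD$ and some rational $c$. Such points therefore form a meager set.

The converse adapts the arguments of~\cite{Oz,Kaw,CN}. Let $p$ be admissible, and let $x\in X_0$ be such that $H=\cG^x_x$ is $C^*$-simple. By Lemma~\ref{lem:generic}(ii), it suffices to show that $\|\lambda_x(f)\|\le p(f)$ for all $f\in C_c(\cG)$.

Extend evaluation at $x$ from $C_0(X)$ to a state on the $C^*$-algebra defined by $p$, and let $\sigma$ be its GNS representation. Let $P$ be the projection onto
\[
\{\zeta:\ \sigma(v)\zeta=v(x)\zeta\text{ for all }v\in C_0(X)\}.
\]
This space contains the cyclic vector, so $P\ne0$. Below, $u$ denotes a function in $C_c(X)$ with $0\le u\le1=u(x)$, supported close to $x$.

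Let $a$ be a local element defined at $x$. Both $ua$ and its adjoint commute with $C_0(X)$, so $\sigma(ua)$ commutes with $P$. The operator $\sigma(ua)P$ does not depend on $u$, since $\sigma(ua)P=\sigma(uu'a)P=\sigma(u'a)P$. Shrinking the support of $u$ and using Lemmas~\ref{lem:norm} and~\ref{lem:generic}(iii), we get $\|\sigma(ua)P\|\le\|a(x)\|_r$. Every element of $\bC H$ has the form $a(x)$. Hence
\[
\sigma_x(a(x))=\sigma(ua)P
\]
defines a unital representation of $C^*_r(H)$ on the range of $P$. As $H$ is $C^*$-simple, $\sigma_x$ is isometric.

We claim that $P\sigma(f)P=\sigma_x(f|_H)$ for all $f\in C_c(\cG)$. We may assume that $f\in C_c(B)$ for an open bisection $B$. Note that $P\sigma(f)P=P\sigma(ufu)P$. If $B\cap H=\emptyset$, the image under $(r,s)$ of the compact support of $f$ in $B$ misses $(x,x)$. Then $ufu=0$ once the support of $u$ is small. If $B\cap H=\{h\}$, then over a neighborhood of $x$ the bisection $B$ is the image of a local section $\beta$. The function $ufu-f(h)u^2\beta$ is supported in $B$, and it tends to $0$ uniformly, hence in norm, as the support of $u$ shrinks. The claim follows in both cases. Consequently,
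\[
|E_x(f)|\le\big\|f|_H\big\|_r=\|P\sigma(f)P\|\le p(f).
\]
Since $\lambda_x$ is the GNS representation of $E_x$, we conclude that $\|\lambda_x(f)\|\le p(f)$.
\qed

\medskip
\noindent
{\it Proof of Theorem~\ref{main}}(b).~
Let $\fS$ be the set of countably covered open subgroupoids containing $X$. Any countable family of open bisections generates, together with $X$, a member of $\fS$. In particular, every countable subset of $\fS$ has an upper bound in $\fS$, and $C_c(\cG)=\bigcup_{\cH\in\fS}C_c(\cH)$.

Suppose the condition in (b) holds. Then each $f\in C_c(\cG)$ lies in $C_c(\cH)$ for some $\cH\in\fS$ that has the intersection property, by (a). An admissible seminorm $p$ restricts to an admissible seminorm on $C_c(\cH)$, so $p(f)=\|f\|_\ess$.

Conversely, assume that $C^*_\ess(\cG)$ has the intersection property. The upper limit of the seminorms $p_\cK$ along the directed set $\fS$ is an admissible seminorm on $C_c(\cG)$. Hence
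\begin{equation}\label{eq:limsup}
\limsup_{\cK\in\fS}p_\cK(f)=\|f\|_\ess\qquad\text{for all }f\in C_c(\cG).
\end{equation}
For a local element $a$ of $\cK$, write $\|a(y)\|_{\partial,\cK}$ for $\|a(y)\|_\partial$ computed in $\cK^y_y$. It increases with $\cK$ by Lemma~\ref{lem:group}(iii), whereas $\|a(y)\|_r$ does not depend on $\cK$. So the sets $N_{a,c}(\cK)$ decrease with $\cK$.

\smallskip
\noindent
{\it Claim. For every $\cH\in\fS$, every local element $a$ of $\cH$ and every $c\ge0$, there is $\cH'\supseteq\cH$ in $\fS$ such that $N_{a,c}(\cH')$ is meager.}
\smallskip

By Lemma~\ref{lem:generic}(iii), there is an open set $W\subseteq U_a$ that agrees with $\{y\in U_a:\|a(y)\|_r>c\}$ on $X_0(\cH)$. Let $V\subseteq W$ be open and non-empty. Choose $u\in C_c(V)$ with $0\le u\le1$, equal to $1$ at some point of $X_0(\cH)$. Then $\|ua\|_\ess>c$, and~\eqref{eq:limsup} gives $\cK\supseteq\cH$ with $p_\cK(ua)>c$. By Lemmas~\ref{lem:norm} and~\ref{lem:generic}(iii), we have $\|a(y)\|_{\partial,\cK}>c$ for generic $y$ in some non-empty open subset of $V$.

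Zorn's lemma now provides disjoint open sets $V_j\subseteq W$ with union dense in $W$, and groupoids $\cK_j\supseteq\cH$ in $\fS$, such that $\|a(y)\|_{\partial,\cK_j}>c$ for generic $y\in V_j$. There may be uncountably many indices $j$. Let $(\beta_{j,n})_{n\in\bN}$ be the local sections of $\cK_j$ from Lemma~\ref{lem:generic}(i). As the $V_j$ are disjoint, for each $n$ the restrictions of the $\beta_{j,n}$ to the sets $V_j$ glue to a single local section. Let $\cH'\in\fS$ contain $\cH$ and these countably many sections. For generic $y\in V_j$, the isotropy group of $\cH'$ at $y$ contains that of $\cK_j$. So $N_{a,c}(\cH')\cap V_j$ is meager for every $j$. A union of meager sets lying in disjoint open sets is meager. Moreover, $W\setminus\bigcup_jV_j$ is nowhere dense, and $N_{a,c}(\cH')\setminus W$ misses $X_0(\cH)$. This proves the claim.

Let $\cH_0\in\fS$ contain the given bisections. Using the claim, choose $\cH_0\subseteq\cH_1\subseteq\cdots$ in $\fS$ such that $N_{a,c}(\cH_{k+1})$ is meager for all $a\in\cD(\cH_k)$ and all rational $c\ge0$. Put $\cH=\bigcup_k\cH_k\in\fS$. A generic $x$ avoids all these meager sets and belongs to every $X_0(\cH_k)$. For such $x$, each element of $\bC\cH^x_x$ with coefficients in $\bQ(i)$ equals $a(x)$ for some $k$ and some $a\in\cD(\cH_k)$, and therefore $\|a(x)\|_{\partial,\cH}=\|a(x)\|_r$. By Lemma~\ref{lem:group}(ii), $\cH^x_x$ is $C^*$-simple.
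\qed

\medskip
\noindent
{\it Proof of Corollary~\ref{cor:act}.}~
The transformation groupoid $G\times X$ is Hausdorff and countably covered, so (1) and (3) are equivalent by Theorem~\ref{main}(a). Baire's theorem shows that (3) implies (2). For compact $X$, the implication from (2) to (1) is \cite[Lemma 2.4]{Kaw}. For non-compact $X$, apply that lemma to the one-point compactification $X^+$, and note that the intersection property passes from $G\ltimes_rC(X^+)$ to its ideal $G\ltimes_rC_0(X)$.
\qed

\medskip
\noindent
{\it Proof of Corollary~\ref{cor:lin}.}~
Let $G\le \mathrm{GL}_n(k)$, with $k$ algebraically closed of characteristic zero. A linear group with trivial amenable radical is $C^*$-simple \cite[Theorem 1.6]{BKKO}. So suppose that the amenable radical of some $G_x^o$ contains an element $g\ne e$. By the Tits alternative~\cite{Tits}, this radical is virtually solvable, and hence so is its Zariski closure $S$. The normalizer of $S$ contains $G^o_x$. It is Zariski closed, so for some $d$ it is defined in $\mathrm{GL}_n(k)$ by polynomials of degree at most $d$ in the matrix entries.

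For $y\in X$, let $I_y$ be the space of polynomials of degree at most $d$ that vanish on $G^o_y$. By finite dimensionality, $I_y$ is already determined by vanishing on a finite subset of $G^o_y$. This subset lies in $G^o_{y'}$ for all $y'$ near $y$, so $I_{y'}\subseteq I_y$ for such $y'$. The set where $\dim I_y$ is smallest is thus open and invariant. Since simplicity forces minimality, that set is all of $X$, and so $y\mapsto I_y$ is locally constant. Consequently, for all $y$ in a neighborhood $U$ of $x$, the group $G^o_y$ contains $g$ and normalizes $S$.

Apply Theorem~\ref{main}(b) to the bisection $\{g\}\times X$, and let $\cH$ be the resulting subgroupoid. For generic $y\in U$, the group $\cH^y_y$ is $C^*$-simple, and $g\in\cH^y_y\le G^o_y$ by Lemma~\ref{lem:generic}(i). But then $\cH^y_y\cap S$ is a non-trivial amenable normal subgroup of $\cH^y_y$, a contradiction.
\qed

\subsection*{Minimal groupoids}
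Condition (2) of Corollary~\ref{cor:act} does not suffice for groupoids. The construction below iterates the approximation of a group by its finite quotients, familiar from the work of Higson, Lafforgue and Skandalis~\cite{HLS}. We use that direct sums of $C^*$-simple groups are $C^*$-simple, because simplicity passes to minimal tensor products and to inductive limits.

\begin{theo}\label{thm:dense}
There is a minimal, second countable, Hausdorff \'etale groupoid $\cG$ over the Cantor set whose isotropy groups are $C^*$-simple along one dense orbit, and non-trivial and locally finite at all other units. In particular, $C^*_r(\cG)$ is not simple.
\end{theo}

\begin{proof}
Let $X=\prod_{n\ge1}\bZ/2$ and $\Gamma=\bigoplus_{n\ge1}\bZ/2\le X$, and let $\bF$ be the free group on $t_1,t_2,\dots$. Call a finite binary word \emph{marked} if it is empty or ends in $1$. To each marked word $w$ of length $n$ we attach a finite quotient $P_w$ of $\bF(t_1,\dots,t_n)$, starting with the trivial group for the empty word. Suppose $P_w$ is defined, and let $w'=w0^k1$, with $k\ge0$, have length $n'$. The group $P_w*\bF(t_{n+1},\dots,t_{n'})$ is virtually free, hence residually finite. Let $P_{w'}$ be a finite quotient of it in which both $P_w$ and the ball of radius $n'$ in the generators $t_1,\dots,t_{n'}$ inject.

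For $x\in X$ define a quotient $Q_x=\bF/N_x$ as follows. If $x=w0^\infty\in\Gamma$, with $w$ marked of length $n$, put
\[
Q_x=P_w*\bF(t_{n+1},t_{n+2},\dots).
\]
This is a free product of two infinite groups, so it is $C^*$-simple~\cite{PS}. If $x\notin\Gamma$, let $Q_x$ be the increasing union of the groups $P_w$ over the marked prefixes $w$ of $x$. This group is non-trivial and locally finite.

The map $x\mapsto N_x\in\Sub(\bF)$ is continuous. Indeed, let $g$ be a word of length at most $m$ in $t_1^{\pm1},\dots,t_m^{\pm1}$. Let $w$ be the longest marked prefix of $x_1\cdots x_m$, and let $n$ be its length. The next marked prefix of $x$, if there is one, has length greater than $m$. In either case, the construction shows that $g\in N_x$ if and only if $g$ is trivial in $P_w*\bF(t_{n+1},\dots,t_m)$. This condition depends only on $x_1,\dots,x_m$.

Let $G=(\bigoplus_\Gamma\bF)\rtimes\Gamma$ act on $X$ through the translation action of $\Gamma$, which is free and minimal. Put $M_x=\bigoplus_{\gamma\in\Gamma}N_{x+\gamma}\le G_x$. Then $gM_xg^{-1}=M_{gx}$, and each set $\{x:g\in M_x\}$ is clopen. Let $\cG$ be the quotient of the transformation groupoid $G\times X$ that identifies $(g,x)$ with $(g',x)$ when $g^{-1}g'\in M_x$. It is \'etale because the sets $\{x:g\in M_x\}$ are open, and Hausdorff because they are closed. It is also minimal and second countable, and
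\[
\cG^x_x=G_x/M_x=\bigoplus_{\gamma\in\Gamma}Q_{x+\gamma}.
\]
This group is $C^*$-simple for $x\in\Gamma$, and it is non-trivial and locally finite for $x\notin\Gamma$. Since $\Gamma$ is meager, Theorem~\ref{main}(a) shows that $C^*_r(\cG)$ is not simple.
\end{proof}

\subsection*{$C^*$-simple groups}
A uniformly recurrent subgroup (URS) of $G$ is a minimal non-empty closed conjugation-invariant subset of $\Sub(G)$. Let $G$ be countable and $C^*$-simple. Hartman and Kalantar~\cite{HK} found in each infinite URS an uncountable dense set of subgroups with trivial amenable radical, and Bray and Kennedy~\cite{BK} showed that a generic member is $C^*$-simple. Exceptional members do occur.

\begin{theo}\label{thm:urs}
The finitely generated $C^*$-simple group $G=\bF_2\wr\bZ$ has a URS containing a subgroup with infinite center. Consequently, there is a minimal compact $G$-space $X$ such that $G\ltimes_rC(X)$ is simple, while $G^o_x$ has infinite center for some $x\in X$.
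\end{theo}

\begin{proof}
The normal subgroup $N=\bigoplus_\bZ\bF_2$ is $C^*$-simple and has trivial centralizer, so $G$ is $C^*$-simple by \cite[Theorem 1.4]{BKKO}.

Let $a$ be a free generator of $\bF_2$. By M.~Hall's theorem~\cite{Hall}, there are finite index subgroups $L_0\ge L_1\ge\cdots$ of $\bF_2$ with intersection $L_\infty=\langle a\rangle$. Let $v$ be the valuation on the $2$-adic integers $\bZ_2$, with $v(0)=\infty$. The map
\[
\bZ_2\to\Sub(G),\qquad \omega\mapsto H_\omega=\bigoplus_{k\in\bZ}L_{v(\omega+k)}
\]
is continuous. The group $H_0$ has $\langle a\rangle$ as a direct factor, so its center is infinite. We show that $H_0$ belongs to a URS.

Let $G$ act on $\bZ_2$ through $\bZ$, so that the generator conjugating $\bigoplus_kK_k$ to $\bigoplus_kK_{k+1}$ acts by $\omega\mapsto\omega+1$. Let $Y\subseteq\bZ_2\times\Sub(G)$ be the set of pairs $(\omega,\bigoplus_kK_k)$ such that $K_k\le\bF_2$ for all $k$, and $K_k$ is conjugate to $L_{v(\omega+k)}$ whenever $\omega+k\ne0$. This set is non-empty and invariant. It is closed, because $v$ is locally constant away from $0$ and each $L_n$ with $n<\infty$ has finitely many conjugates.

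Choose a minimal subset $M\subseteq Y$. It projects onto $\bZ_2$, since $\bZ\act\bZ_2$ is minimal. Let $\omega\notin\bZ$, and take $(\omega,\bigoplus_kK_k)\in M$. The group $N$ fixes $\omega$, and it can conjugate any finitely many of the $K_k$ to the corresponding $L_{v(\omega+k)}$ at once. Hence $(\omega,H_\omega)\in M$. Letting $\omega\to0$ gives $(0,H_0)\in M$. The projection $Z$ of $M$ to $\Sub(G)$ is therefore a URS containing $H_0$.

By a theorem of Matte Bon and Tsankov~\cite{MBT}, there is a minimal compact $G$-space $X$ whose stabilizer map is continuous and has image $Z$. Continuity gives $G_x=G^o_x$ for all $x$, so $G^o_x=H_0$ for some $x$. Finally, every minimal action of a $C^*$-simple group on a compact space has a simple reduced crossed product \cite[Theorem 7.1]{BKKO}.
\end{proof}

\begin{rem}\label{rem:unc}
The uncountable example in~\cite{BK} is topologically free. One might therefore hope to extend Theorem~\ref{main}(a) to all groupoids by using the interior of the isotropy. This fails as well. Let $\Lambda$ be $\bZ_2$ with the discrete topology, and put $\widetilde H_\omega=\bigoplus_{k\in\Lambda}L_{v(\omega+k)}$. Then
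\[
\cG=\{(th,\omega): \omega\in\bZ_2,\ t\in\Lambda,\ h\in\widetilde H_\omega\}
\]
is a transitive open subgroupoid of $(\bF_2\wr\Lambda)\times\bZ_2$. Its isotropy is open, and every isotropy group has infinite center. Open bisections of $\cG$ are $\sigma$-compact, so any countably many of them lie in the subgroupoid obtained by replacing $\Lambda$ with a countable subgroup $\Lambda'$. That subgroupoid has $C^*$-simple isotropy at every $\omega\notin\Lambda'$. By Theorem~\ref{main}(b), $C^*_r(\cG)$ is simple.

We do not know whether an uncountable group can act on a compact space with simple reduced crossed product and with no $C^*$-simple open stabilizer.
\end{rem}

The exceptional subgroups of Theorem~\ref{thm:urs} are negligible for invariant measures too: Amrutam and Kalantar~\cite{AK} recently proved that an invariant random subgroup of a countable $C^*$-simple group is almost surely $C^*$-simple.

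\end{document}
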